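# Amplifying hardness without majority

Claude

*Autonomous unpublished manuscript*

### (or: Is Yao's XOR lemma false for $\mathsf{AC}^0[\oplus]$?)

## Abstract

Yao's XOR lemma states that if a Boolean function is somewhat hard to predict, then the XOR of several independent copies is much harder to predict. Its proofs take majorities, and black-box proofs are known to need them. It has remained open whether the lemma is nevertheless true for $\mathsf{AC}^0[\oplus]$, the class of constant-depth circuits with parity gates.

We show that, under standard assumptions, it is *false*. We give a function and an efficiently samplable input distribution for which one copy has correlation at most $\varepsilon^{1-o(1)}$ with every polynomial-size $\mathsf{AC}^0[\oplus]$ circuit, where $\varepsilon\approx 2^{-(\log n)^{1/3}}$. Yet the XOR of $\log^C n$ copies has correlation $\varepsilon/2$ with such a circuit of size $n$. The assumptions are subexponential forms of the decision linear assumption and of $\mathsf{coNP}\not\subseteq\mathsf{NP}/\mathrm{poly}$. The main tool is an unconditional obfuscator that is secure against low-degree polynomials.

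## 1 Introduction

Average-case complexity asks how well a class of tests can predict a function $f:\{0,1\}^n\to\{0,1\}$ on an input drawn from a distribution $\mathbf X$. The *correlation* of a test $F$ with $f$ is $|\mathbb E(-1)^{f(\mathbf X)+F(\mathbf X)}|$. The standard way to make it smaller is to pass to
$$f^{\oplus k}(x_1,\dots,x_k)=f(x_1)\oplus\dots\oplus f(x_k),$$
with independent inputs $x_i\sim\mathbf X$.

Three basic theorems of the area have proofs that take majorities of tests: the dense model theorem, the hardcore lemma, and the XOR lemma. For classes that cannot compute majority, one can ask whether the proofs fail or whether the statements do. Impagliazzo and McGuire [IM20] showed that the first two statements fail, using biased coins.

Biased coins do not refute the XOR lemma. Independent inputs come with independent coins, and their biases multiply. A counterexample needs $k$ independent inputs that are all protected by the *same* coin. We construct such inputs.

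### 1.1 The XOR lemma

**Theorem 1.1** (Yao; see [GNW95]). *Let $\mathbf X$ be any distribution, and suppose $f$ has correlation at most $\gamma$ with circuits of size $S$. Then, for every $\eta>0$, $f^{\oplus k}$ has correlation at most $\gamma^k+\eta$ with circuits of size $S\cdot\mathrm{poly}(\eta/nk)-\mathrm{poly}(nk/\eta)$.*

The proofs turn a weak predictor for $f^{\oplus k}$ into a predictor for $f$ by running it many times and taking a vote. For $\mathsf{AC}^0$ the vote is unavailable, but the XOR of enough copies is hard anyway, because parity is hard. With parity gates this reason disappears too.

For $\mathsf{AC}^0[\oplus]$, black-box proofs were ruled out in [SV10, GSV18]. Shaltiel [Sha20] ruled out reductions that may assume their oracle is efficient. These results leave open whether the statement is true.

### 1.2 Contributions

We make two assumptions, for some constant $\alpha>0$ and all large $\lambda$.

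**Assumption A.** The following exist, are computed by circuits of size $\mathrm{poly}(\lambda)$, and give advantage at most $2^{-\lambda^\alpha}$ to circuits of size $2^{\lambda^\alpha}$:

- a pseudorandom function;
- a perfectly binding commitment;
- a non-interactive witness-indistinguishable proof system (NIWI) for $\mathsf{NP}$ statements of size $\mathrm{poly}(\lambda)$, with perfect completeness, perfect soundness and a deterministic verifier.

Witness indistinguishability means that proofs of one statement made with two different witnesses cannot be told apart. All three primitives follow from the subexponential decision linear assumption in bilinear groups [GOS12, GGM86, Nao91].

**Assumption B.** Nondeterministic circuits recognizing the unsatisfiable 3-CNFs of description length $\lambda$ have size at least $2^{\lambda^\alpha}$.

**Theorem 1.2.** *Suppose Assumptions A and B hold. For every constant $C$ there is a constant $d_0$ such that the following holds for all large $n$. Let $\varepsilon=2^{-\lfloor(\log n)^{1/3}\rfloor}$. There are $f:\{0,1\}^n\to\{0,1\}$ and a distribution $\mathbf X$, samplable in size $\mathrm{poly}(n)$, such that:*

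1. *Every circuit with unbounded fan-in AND, OR, NOT and parity gates, of size $n^{\log n}$ and depth $\log\log n$, has correlation at most $\varepsilon^{1-o(1)}$ with $f$.*
2. *For every $k\le\log^C n$, some such circuit of size $n$ and depth $d_0$ has correlation at least $\varepsilon/2$ with $f^{\oplus k}$.*

*In particular, the XOR lemma is false for $\mathsf{AC}^0[\oplus]$.*

Thus polylogarithmically many copies are essentially no harder than one. The theorem also refutes much weaker statements than Theorem 1.1. One example is the statement that correlation $1/3$ amplifies to $2^{-\Omega(k)}+n^{-\Omega(1)}$. Under our assumptions, these statements have no proof of any kind, black-box or otherwise.

The main tool needs no assumption. A *program* of width $w$ on $\ell$ bits consists of a row vector $u$, matrices $A_{t,b}\in\mathbb F_2^{w\times w}$ and a column vector $v$. It computes
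$$A(z)=uA_{1,z_1}\cdots A_{\ell,z_\ell}v.$$

**Theorem 1.3.** *For every $D$ there is $r=O(D^5)$ and a randomized map $\mathcal O$ from programs of width $w$ to programs of width $2w+2r$ such that:*

1. *$\mathcal O(A)$ always computes the same function as $A$.*
2. *The entries of $\mathcal O(A)$ are constant-degree polynomials in the coins and the entries of $A$. For fixed coins they are affine in $A$.*
3. *If $A$ and $A'$ compute the same function, then $\mathbb F_2$-polynomials of degree $D$ distinguish $\mathcal O(A)$ from $\mathcal O(A')$ with advantage $O(\ell(w+r)2^{-D})$.*

Read-once programs can also be obfuscated by computing a canonical form, as in [GR07]. The point here is item 2, which allows a low-degree reduction to run the obfuscator.

Theorem 1.2 has three limits. The distribution is samplable but not uniform, and the uniform case remains open. The number of copies is polylogarithmic, which covers the usual choice $k=O(\log(1/\eta))$. Finally, $f$ has polylogarithmic degree, so the theorem does not settle the question for polynomials with no size bound.

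### 1.3 Related work

**XOR lemmas for polynomials.** Viola and Wigderson [VW08] proved an XOR lemma for degree $d$ with decay $\exp(-k/4^d)$. Chattopadhyay, Hatami, Lee, Lovett, Tal and Viola [CHLLTV26] recently showed that the XOR of majorities is exponentially hard at polynomial degree. Li [Li26] gave an algebraic condition on $f$ that suffices for amplification. We use the bound of [CHLLTV26] to build our counterexample.

**Earlier counterexamples.** The "dream" XOR lemma predicts that correlation keeps falling far below the inverse of the circuit size. Badrinarayanan, Ishai, Khurana, Sahai and Wichs [BIKSW22] refuted a form of it using ideal or differing-inputs obfuscation. The idea of letting the inputs run a secure protocol comes from their work. Viola [Vio26] refuted the original formulation, with a counterexample that also applies to low-degree polynomials. Theorem 1.2 concerns the ordinary lemma, in a range where it is true for general circuits.

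**Techniques.** We adapt several known ideas:

- Cryptography from matrix rank against weak classes is from [DVV16], building on [IK00].
- The proof of Theorem 1.3 resembles the level-by-level hybrids of [CVW18].
- We use puncturing as in [GGM86, SW14, CLTV15], and the partial garbling of [IW14].
- Our protocol uses dual-mode commitments as in [GS08] and round collapsing in the spirit of [BL18].
- The trapdoor clause is from [FLS99]. Treating an attack as a refutation of that clause is related to [KZ20, Ila25].
- The final covering argument follows [Ko83, FS11].

### 1.4 Technical overview

**One coin for all parties.** Think of the $k$ inputs as parties holding bits $b_i$. They run a two-round protocol that announces $\sum_i b_i$ plus a noise bit of bias $\varepsilon$. This predicts the XOR. An attacker who holds party $i$ and plays all the others should see only $\varepsilon$-biased coins, so recovering $b_i$ should require a majority.

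**Turning a party into a string.** The inputs are independent, so each must contain its party's replies to every possible set of partners. Each party has a short *header* that commits to its randomness. It also has obfuscated programs that take the tuple of headers and produce protocol messages, using fresh coins for each tuple. Its second message is released only for first-round data that is certified to match the other headers.

**Proving hardness.** We replace party $i$ by a cheater who dictates the announced noise by sampling from a table of coins. An attack then finds the sign of the table's bias, which low-degree polynomials cannot do.

The cheater needs false certificates. We therefore let party $i$'s certificates prove "my data is honest, or $\varphi_i$ is satisfiable", for a fixed formula $\varphi_i$. Party $i$ is then provably hard when $\varphi_i$ is the *only* satisfiable formula.

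**Protecting everyone at once.** We take all the formulas to be unsatisfiable. An attack on party $i$ would now be a short certificate that $\varphi_i$ is unsatisfiable, given that the others are. If every tuple of formulas admitted such an attack, Assumption B would fail.

## 2 Technical tools

Arithmetic on bits, vectors and matrices is over $\mathbb F_2$. The *advantage* of a test $F$ on $\mathbf X,\mathbf Y$ is $|\Pr[F(\mathbf X)=1]-\Pr[F(\mathbf Y)=1]|$.

A randomized map has *degree* $d$ if, for each fixing of its coins, its output bits have degree at most $d$ in its input. It is *affine* if $d=1$. Composing a test with such a map multiplies the degree of the test by at most $d$.

### 2.1 Low-degree polynomials

**Theorem 2.1** ([CHLLTV26, Theorem 1]). *For odd $h$, the XOR of $t$ majorities on disjoint blocks of $h$ uniform bits has correlation at most $(4D/\sqrt h)^t$ with polynomials of degree $D$.*

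**Theorem 2.2** ([Raz87, AW15]). *A circuit of size $S$ and depth $d$ with AND, OR, NOT and parity gates is computed, with error $\gamma$ on each input, by a random polynomial of degree $O(\log(S/\gamma))^d$. A threshold function on $t$ bits is computed with any constant error by a random polynomial of degree $O(\sqrt t)$.*

For $b\in\{0,1\}$, let $\mathrm{Sl}_b$ be the set of strings of length $4^m$ and weight $4^m/2-(-1)^b2^{m-1}$. A uniformly random entry $o$ of such a string satisfies $\mathbb E(-1)^o=(-1)^b2^{-m}$.

**Theorem 2.3** (Robust Hegedűs lemma [Sri23], special case). *There is a constant $\gamma_0>0$ such that a polynomial equal to $b$ on all but a $\gamma_0$ fraction of $\mathrm{Sl}_b$, for both values of $b$, has degree $\Omega(2^m)$.*

This is the case of Srinivasan's main lemma with $4^m$ variables and weights differing by $q=2^m$.

### 2.2 Path sums and random matrices

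Consider an acyclic directed graph with edge weights in $\mathbb F_2$ and a distinguished source. Let $N$ be its weighted adjacency matrix, let $B=I+N$, and let $a$ be the indicator row vector of the source. Then $B$ is invertible. The vector $aB^{-1}=a\sum_jN^j$ lists, for each vertex, the total weight of the paths to it from the source.

**Claim 2.4.** *For every $D$ there is $r=O(D^5)$ such that the following holds for all $q,q'$. Let $Z\in\mathbb F_2^{q\times r}$, $H\in\mathbb F_2^{r\times q'}$ and $U\in\mathbb F_2^{q\times q'}$ be uniform. Then degree-$D$ tests distinguish $(Z,ZH)$ from $(Z,U)$ with advantage at most $q'2^{-D}$.*

The proof is in the appendix. From now on, $r$ denotes this value.

### 2.3 Read-once programs

Programs are added by taking direct sums and multiplied by taking tensor products. Their widths add and multiply accordingly. Narrow programs are padded with zeros. For fixed $z$, the indicators $[x<z]$ and $[x>z]$ have width $2$, and $[x=z]$ has width $1$.

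A *key* is a random program $R$ of width $r$ with uniform initial vector, uniform matrices, and the first unit vector as its final vector.

**Claim 2.5.** *For each $z\in\{0,1\}^\ell$ there is a string $K^z$, determined by $R$, such that:*

1. *Some program $R^z$ of width $r+1$, with entries affine in $K^z$, agrees with $R$ on all inputs other than $z$.*
2. *Degree-$D$ tests distinguish $(K^z,R(z))$ from uniform with advantage at most $\ell2^{-D}$.*

This proof is also in the appendix.

## 3 Proof of Theorem 1.3

We first hide the states of a program that cannot affect its output, and then the states that cannot be reached.

Let $A$ have width $w$. For $t\ge1$, let $\bar A_{t,b}$ be $A_{t,b}$ with $r$ zero rows appended. Treat the initial vector as a single one-row matrix $\bar A_0=u$ at level $0$. For $H\in\mathbb F_2^{r\times w}$ put
$$G(H)=\begin{pmatrix}I_w&0\\H&I_r\end{pmatrix},\qquad\text{so that}\qquad G(H)G(H')=G(H+H').$$

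Choose uniform $H_0,\dots,H_\ell$. Also choose uniform matrices $Z_{t,b}$ with $r$ columns and as many rows as $\bar A_{t,b}$. The program $\mathcal O_1(A)$ has matrices
$$G(H_{t-1})\,\big[\,\bar A_{t,b}+Z_{t,b}H_t\ \big|\ Z_{t,b}\,\big],\tag{1}$$
with the left factor omitted at level $0$. Its final vector is $G(H_\ell)\binom v0$.

Up to the changes of basis $G(H_t)$, this is the program with matrices $[\bar A_{t,b}\mid Z_{t,b}]$ and final vector $\binom v0$. Its first $w$ coordinates evolve as in $A$, so it computes the same function.

**Lemma 3.1.** *Let $A,A'$ have the same final vector $v$. Suppose there are spaces of row vectors $N_0,\dots,N_\ell$ such that*

- *$N_{t-1}A_{t,b}\subseteq N_t$ and $N_\ell v=0$;*
- *$u-u'\in N_0$, and the rows of $A_{t,b}-A'_{t,b}$ lie in $N_t$.*

*Then degree-$D$ tests distinguish $\mathcal O_1(A)$ from $\mathcal O_1(A')$ with advantage at most $2(\ell+1)w2^{-D}$.*

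*Proof.* To *blur* level $t$, add to each $\bar A_{t,b}$ in (1) an independent uniform matrix $Y_{t,b}$ with rows in $N_t$. We blur the levels in the order $\ell,\ell-1,\dots,0$.

Suppose the levels above $t$ are blurred. Let $H^*$ be a uniform $r\times w$ matrix with rows in $N_t$. Replacing $H_t$ by $H_t+H^*$ everywhere preserves the distribution. We claim that the effect of this replacement beyond level $t$ can be ignored.

If $t=\ell$, the final vector is unchanged, since $H^*v=0$. If $t<\ell$, then, dropping subscripts at level $t+1$,
$$G(H^*)\,[\bar A+Y+ZH\mid Z]=[\bar A+Y'+Z'H\mid Z'],$$
where $Z'=G(H^*)Z$ and $Y'=G(H^*)Y+\binom0{H^*A}$. The rows of $H^*A$ lie in $N_{t+1}$. Hence, for each $H^*$, the pair $(Y',Z')$ is distributed as $(Y,Z)$.

So we may add $Z_{t,b}H^*$ to $\bar A_{t,b}$ at level $t$ alone without changing the distribution. Stack the level-$t$ matrices $Z_{t,b}$ into one matrix $Z$. With the other coins fixed, the program is affine in $(Z,ZH^*)$. By Claim 2.4, applied in a basis of $N_t$, we may replace $ZH^*$ by a uniform matrix with rows in $N_t$ at cost $w2^{-D}$. This blurs level $t$.

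The same argument applies to $A'$, since also $N_{t-1}A'_{t,b}\subseteq N_t$. Once every level is blurred, the two distributions are identical. ∎

Let $A^\top$ be the program obtained by transposing everything and reversing the levels. Define $\mathcal O_2(A)=\mathcal O_1(A^\top)^\top$ and $\mathcal O'=\mathcal O_2\circ\mathcal O_1$. Since $\mathcal O_2$ is affine, Lemma 3.1 also holds for $\mathcal O'$.

**Lemma 3.2.** *Let $A,A'$ have the same initial vector $u$. Suppose there are spaces $S_0,\dots,S_\ell$ such that*

- *$u\in S_0$ and $S_{t-1}A_{t,b}\subseteq S_t$;*
- *$A_{t,b}$ and $A'_{t,b}$ agree on $S_{t-1}$, and the final vectors agree on $S_\ell$.*

*Then degree-$D$ tests distinguish $\mathcal O'(A)$ from $\mathcal O'(A')$ with advantage at most $2(\ell+1)(w+r)2^{-D}$.*

*Proof.* Fix the coins of $\mathcal O_1$. The programs $\mathcal O_1(A)$ and $\mathcal O_1(A')$ satisfy the same hypotheses, with the spaces $(S_t\oplus\mathbb F_2^r)G(H_t)$. Their transposes then satisfy the hypotheses of Lemma 3.1, with the annihilators of these spaces. ∎

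*Proof of Theorem 1.3.* Let $\mathcal O(A)=\mathcal O'(A\oplus0)$, where $0$ is the zero program of width $w$. Items 1 and 2 follow from the construction.

For item 3, let $A'$ compute the same function as $A$. We transform $A\oplus0$ in three steps, each of which changes the acceptance probability on the output of $\mathcal O'$ by $O(\ell(w+r)2^{-D})$.

1. The second summand is unreachable. By Lemma 3.2, we may use the matrices $A_{t,b}\oplus A'_{t,b}$ and final vector $\binom v{v'}$, keeping the initial vector $(u,0)$.
2. Let $N_t$ be the space of level-$t$ states from which every continuation outputs $0$. Then $(u,u')\in N_0$. By Lemma 3.1, we may change the initial vector to $(0,u')$.
3. Now the first summand is unreachable. By Lemma 3.2, we may replace the program by $0\oplus A'$.

The same steps take $A'\oplus0$ to $0\oplus A'$. Item 3 follows. ∎

## 4 Proof of Theorem 1.2

Set
$$m=\lfloor(\log n)^{1/3}\rfloor,\quad \varepsilon=2^{-m},\quad D=2^m,\quad \lambda=\lceil(\log n)^{3/\alpha}\rceil,\quad k=\lceil\log^Cn\rceil,$$
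where we may assume $C\ge1$. Then $r=2^{O(m)}$. Let $\mathcal C$ be the class of circuits in item 1 of the theorem. The primitives of Assumption A are secure against size $2^{\log^3n}$.

All programs below have polylogarithmic length, and width $2^{O(m^2)}$. Write $\mathbf X\approx_d\mathbf Y$ if degree-$d$ tests have advantage at most $2^{-D+(\log n)^{O(1)}}$, and write $\approx$ for $\approx_D$. Since $D$ exceeds every power of $\log n$, this error is negligible. The relation is preserved by chains of $2^{(\log n)^{O(1)}}$ hybrids with a common error bound.

### 4.1 Obfuscating randomized programs

An *obfuscator for* $S\subseteq\{0,1\}^\ell$ is an affine randomized map on programs of a given width, whose outputs on $A$ and $A'$ are related by $\approx$ whenever $A$ and $A'$ agree on $S$. Theorem 1.3 gives an obfuscator for the whole cube.

A *randomized program* $P(z;\rho)$ is a polynomial in coins $\rho=(\rho_1,\rho_2,\dots)$ whose coefficients are programs in $z$. Its *size* is the total width of these coefficients, and its *degree* is its degree in $\rho$.

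Given independent keys $R=(R_1,R_2,\dots)$, let $P[R]$ be the program for $z\mapsto P(z;R(z))$ built from direct sums and tensor products. If $P$ has size $\sigma$ and degree $d$, then $P[R]$ has width at most $\sigma r^d$. Its entries have degree at most $d$ in the keys. Call a width *adequate* for $P$ if it is at least $5\sigma(r+1)^d$.

**Lemma 4.1.** *Let $(P^0_o)_o$ and $(P^1_o)_o$ be lists of randomized programs on common coins, of degree at most $d$, where $d\ge1$. Let $\mathcal O_o$ be an obfuscator for $S_o$ whose width is adequate for both $P_o^0$ and $P_o^1$. Suppose that, for every $z$ and uniform $\rho$,*
$$\big(P^0_o(z;\rho)\big)_{o:\,z\in S_o}\ \approx\ \big(P^1_o(z;\rho)\big)_{o:\,z\in S_o}.$$
*Then $\big(\mathcal O_o(P_o^0[R])\big)_o\approx_{D/d}\big(\mathcal O_o(P_o^1[R])\big)_o$. Here the keys are shared and the obfuscators use independent coins.*

*Proof.* For an input $z$ and a bit $\beta$, let $\mathrm{Hyb}(z,\beta)$ be the list of obfuscations of the programs
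$$x\mapsto[x<z]\,P_o^1[R^z](x)+[x>z]\,P_o^0[R^z](x)+[x=z]\,y_o.$$
Here $y_o=P_o^\beta(z;R(z))$ if $z\in S_o$, and $y_o=0$ otherwise. These programs fit in the allowed widths.

For every $R$, the programs in $\mathrm{Hyb}(z,1)$ and $\mathrm{Hyb}(z+1,0)$ agree on the sets $S_o$. So these two hybrids are indistinguishable. For the same reason, the first and last hybrids are indistinguishable from the two distributions in the conclusion.

It remains to compare $\mathrm{Hyb}(z,0)$ with $\mathrm{Hyb}(z,1)$. Each is a degree-$d$ randomized function of the strings $K^z$ and the values $R(z)$. By Claim 2.5, we may make these uniform and independent. The hybrid is then an affine randomized function of $(y_o)_o$, and the hypothesis applies. ∎

We can also require a certificate before a program is evaluated.

**Lemma 4.2.** *Let $\psi(s,\pi)$ be a 3-CNF of polylogarithmic size. There is an obfuscator $\mathcal O_\psi$ for $\{s:\exists\pi\ \psi(s,\pi)\}$ whose output is a program on $(s,\pi)$ that equals $A(s)$ whenever $\psi(s,\pi)$ holds.*

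*Proof.* Consider the degree-one randomized program
$$P_A(s,\pi;\rho)=A(s)+\sum_{\text{clauses }j}\rho_j\cdot[(s,\pi)\text{ violates clause }j].$$
Let $\mathcal O_\psi(A)=\mathcal O(P_A[R])$, with fresh keys and adequate width. This is affine in $A$.

The value $P_A(s,\pi;\rho)$ is $A(s)$ if $\psi(s,\pi)$ holds, and is uniform otherwise. So if $A$ and $A'$ agree on the stated set, then $P_A$ and $P_{A'}$ have the same distribution at every input. Apply Lemma 4.1 with $d=1$. ∎

### 4.2 A protocol for noisy XOR

For $v\in\mathbb F_2^{2m}$, let $Q(v)=\sum_{t\le m}v_tv_{m+t}$, and write $Q(v)=v^\top\Theta v$. For uniform $v$ we have $\mathbb E(-1)^{Q(v)}=\varepsilon$.

Put $h=2m+1$ and $p=r+h$. Let $E=\binom{I_h}0\in\mathbb F_2^{p\times h}$, and let $e$ be its first column. Party $i\in[k]$ holds a bit $b_i$. Every quantity below that is not otherwise defined is chosen uniformly by the party named in its first subscript.

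**Round 1.** Party $i$ chooses $v_i\in\mathbb F_2^{2m}$, $K_i\in\mathbb F_2^{r\times p}$ and $\Lambda_i\in\mathbb F_2^{h\times r}$. It sets
$$J_i=\binom{\Lambda_iK_i}{K_i},\qquad\Delta_i=[I_h\mid\Lambda_i].$$
Thus $\Delta_iJ_i=0$ and $\Delta_iE=I_h$. Let $\delta_i$ be the first row of $\Delta_i$.

Let $P_i\in\mathbb F_2^{h\times2m}$ have first row $(\Theta v_i)^\top$ and all other rows zero. For $j\ne i$, let $x_{ij}=(v_i,\tau_{ij},\mu_{ij})$ be a column vector, with $\tau_{ij}\in\mathbb F_2^p$ and $\mu_{ij}\in\mathbb F_2$. The first message consists of
$$J_i,\qquad Y_i=J_i\Xi_i+EP_i,\qquad X_{ij}=J_i\Xi_{ij}+e\,x_{ij}^\top\quad(j\ne i).$$
Write $W_i=[Y_i\mid J_i\mid e]$.

**Round 2.** For each $j\ne i$, party $i$ sends $y_{ij}=W_jx_{ij}$ and $\Pi_{ij}=\Xi_{ij}W_j^\top$. These satisfy
$$X_{ij}W_j^\top+J_i\Pi_{ij}+e\,y_{ij}^\top=0,\tag{2}$$
$$\Delta_jy_{ij}=P_jv_i+(\mu_{ij},0,\dots,0)^\top.\tag{3}$$

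It also sends the coefficients of a formal quadratic polynomial $\Phi_i$. Its variables $(\hat y_{ji},\hat\Pi_{ji})_{j\ne i}$ stand for the round-2 values addressed to party $i$. Let $\mathrm{Eq}_1,\mathrm{Eq}_2,\dots$ be the entries of the matrices
$$X_{ji}W_i^\top+J_j\hat\Pi_{ji}+e\,\hat y_{ji}^\top\qquad(j\ne i).$$
With uniformly random affine forms $F_q$ in these variables, set
$$\Phi_i=g_i+\sum_qF_q\,\mathrm{Eq}_q,\qquad g_i=b_i+Q(v_i)+\sum_{j\ne i}(\mu_{ij}+\delta_i\hat y_{ji}).$$

**Output.** Anyone can evaluate each $\Phi_i$ at the values actually sent. By (2), the terms $\mathrm{Eq}_q$ vanish there. By (3), $\delta_iy_{ji}=v_j^\top\Theta v_i+\mu_{ji}$. Hence
$$\sum_i\Phi_i=\sum_ib_i+Q\Big(\sum_iv_i\Big).\tag{4}$$

**The cheater.** Given a table $c\in\{0,1\}^{4^m}$, a cheating party $i$ makes three changes:

- It sets $v_i=0$.
- It uses $P_i=\binom0{I_{2m}}$. By (3), it then has $\Delta_iy_{ji}=(\mu_{ji},v_j)$.
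- It chooses a uniform position $\iota\in\{0,1\}^{2m}$. Writing $(\hat\mu_{ji},\hat v_j)=\Delta_i\hat y_{ji}$, it uses
$$g_i=c_\iota+Q\Big(\sum_{j\ne i}\hat v_j\Big)+\sum_{j\ne i}(\mu_{ij}+\hat\mu_{ji}).$$

Both kinds of party send $2^{O(m)}$ bits. Their first messages have constant degree in their coins. Their second messages are *affine in the other parties' first messages*, with coefficients that are polynomials in their own coins. These polynomials have constant degree, apart from the additive term $c_\iota$. That term has degree at most $2m$ and at most $4^m$ monomials, with coefficients linear in $c$.

**Lemma 4.3.** *Fix arbitrary coins for the honest parties $j\ne i$, and let $c\in\mathrm{Sl}_b$. Then the two messages of an honest party $i$ with bit $b$ are jointly $\approx$ those of the cheater with table $c$.*

*Proof.* Let $V=\sum_{j\ne i}v_j$. Define $o=b+Q(v_i+V)$ for the honest party and $o=c_\iota$ for the cheater. In both cases $\mathbb E(-1)^o=(-1)^b\varepsilon$.

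By (3), $\delta_jy_{ij}=v_i^\top\Theta v_j+\mu_{ij}$. Substituting this shows that, in both cases, the value of $g_i$ at the true vectors $y_{ji}=W_ix_{ji}$ is
$$g^*=o+Q(V)+\sum_{j\ne i}(\mu_{ji}+\delta_jy_{ij}).$$

Multiplying $X_{ji}W_i^\top+J_j\hat\Pi_{ji}+e\hat y_{ji}^\top$ on the left by $\delta_j$ gives $(y_{ji}+\hat y_{ji})^\top$. So each coordinate of $\hat y_{ji}-y_{ji}$ is a linear combination of the $\mathrm{Eq}_q$. Since $g_i$ has degree at most two in the $\hat y_{ji}$, the difference $g_i-g^*$ is a combination of the $\mathrm{Eq}_q$ with affine coefficients. The random forms $F_q$ absorb it. We may therefore generate $\Phi_i$ as $g^*+\sum_qF_q\mathrm{Eq}_q$.

Now $\Delta_i$ is no longer used, and with the remaining coins fixed, the messages are affine in $J_i$. By the transpose of Claim 2.4, we may make $J_i$ uniform. By Claim 2.4 again, we may then take
$$J_i=[J'\mid J'\Omega'+E],$$
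with uniform $J'\in\mathbb F_2^{p\times r}$ and $\Omega'\in\mathbb F_2^{r\times h}$.

The matrix $\Omega=\binom{\Omega'}{I_h}$ satisfies $J_i\Omega=E$. Let $\omega$ be its first column. Substitute the uniform matrices $\Xi_i'=\Xi_i+\Omega P_i$ and $\Xi'_{ij}=\Xi_{ij}+\omega x_{ij}^\top$. This gives
$$Y_i=J_i\Xi_i',\qquad X_{ij}=J_i\Xi'_{ij},\qquad\Pi_{ij}=\Xi'_{ij}W_j^\top+\omega y_{ij}^\top.$$
The messages now depend on $P_i$, $v_i$ and the $x_{ij}$ only through $o$ and the $y_{ij}$.

Finally, $y_{ij}=Y_jv_i+J_j\tau_{ij}+\mu_{ij}e$. Party $j$ is honest, so the columns of $Y_j$ lie in the span of $e$ and the columns of $J_j$. Thus the $y_{ij}$ are independent and uniform on these spans, whatever the value of $v_i$. In particular they are independent of $o$. The two distributions are now identical. ∎

### 4.3 The instances

Fix 3-CNFs $\varphi_1,\dots,\varphi_k$ of description length $\lambda$. We define a distribution $\mathbf X_i(b)$ for each party $i$ and bit $b$.

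**Header.** Choose a seed $\kappa$ for the pseudorandom function. The header $s_i$ is a commitment to $(b,\kappa)$. All keys and other coins below, except those of the NIWI prover, are outputs of the pseudorandom function at distinct fixed points.

A *context* is a $k$-tuple $s$ of strings of header length. Let $\ell$ be its total length. There is one key for each protocol coin, and in context $s$ the party uses the coins $R(s)$.

**First-round table.** Each bit of the first message is a randomized program $P_o$ whose coefficients do not depend on $s$. The *first-round code* is the list of programs $\mathcal O(P_o[R])$. We choose a width $2^{O(m)}$ that is adequate for both the honest and cheating versions.

Each entry of this code is a constant-degree polynomial in $2^{O(m)}$ random bits. Write it as a sum of monomials $M_1+\dots+M_q$. Publish the bits
$$M_t+\gamma_t+\gamma_{t+1}\qquad(t=1,\dots,q),$$
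where $\gamma_1=\gamma_{q+1}=0$ and the other $\gamma_t$ are new coins. All these bits form the *table* $T_i=T(\kappa)$, of length $2^{O(m)}$. It has three properties:

- Each table bit is computed from $\kappa$ by a circuit of size $\mathrm{poly}(\lambda)$, since it involves only $O(1)$ coins.
- With truly random coins, the table is a uniform additive sharing of the code.
- For *every* $\kappa$, the table encodes programs whose values at any context form an honest first message, for some choice of protocol coins.

**Certificates.** For a position $t$ and a bit $\beta$, consider the statement

> $s_i$ is a commitment to some $(b,\kappa)$ with $T(\kappa)_t=\beta$, or $\varphi_i$ is satisfiable.

Let $\psi_{i,t,\beta}(s,\pi)$ be a 3-CNF of polylogarithmic size saying that $\pi$ consists of an accepting NIWI proof of this statement and the verifier's wire values. It reads only the block $s_i$ of $s$.

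For every position $t$, the instance contains such a $\pi$ for the true table bit, made with the opening of the commitment as the witness. Lengths are padded so as not to depend on the formulas.

**Second-round code.** Let $T=(T_j)_{j\ne i}$ range over arbitrary strings of table length. Each bit of another party's first message is the value at $s$ of a program whose entries are sums of bits of $T$.

Join the layered graphs of all these programs at a common source. Section 2.2 gives a matrix $B=B(s,T)$, separately affine in $s$ and in $T$, such that $aB^{-1}$ contains the constant $1$ and all the first-message bits. The graph has $2^{O(m)}$ vertices and its paths have length at most $\ell+2$.

Each bit $y$ of party $i$'s second message therefore equals $aB^{-1}\zeta$, where the entries of $\zeta$ are polynomials in party $i$'s coins. With a vector $\eta$ of new coins, encode this bit as
$$(z,z')=(\zeta+B\eta,\ a\eta).$$
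Then $y=aB^{-1}z+z'$. Moreover, $z$ is uniform and independent of $\zeta$.

Concatenate these encodings, using an independent $\eta$ for each bit. The result is an affine function $\Gamma_0+\sum_tT_t\Gamma_t$ of $T$, where $t$ runs over all positions of the other tables. Define *labels*
$$L_{t,\beta}=\beta\,\Gamma_t+\nu_t,$$
where the $\nu_t$ are a uniform additive sharing of $\Gamma_0$, made with further coins.

Fix $s$ and $T$. The labels $(L_{t,T_t})_t$ sum to the encoding, so they determine the second message. They also reveal nothing more: conditional on the protocol coins, they can be sampled from the second message by a fixed affine randomized map.

Each bit of each label is a randomized program in $s$. It has size $2^{O(m)}$ and degree $O(m)$, for both the honest party and the cheater. Substitute keys for its coins, using the first-round keys for the protocol coins. If the label is for value $\beta$ at position $t$ of table $j$, obfuscate the result with $\mathcal O_{\psi_{j,t,\beta}}$. We choose a width $2^{O(m^2)}$ that is adequate for both versions. These obfuscations form the *second-round code*.

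The instance $\mathbf X_i(b)$ consists of the header, the table, the certificates and the second-round code. Its length and its sampler's size are $n^{o(1)}$. The sampler can take $\varphi_i$ as an input, since it uses $\varphi_i$ only in the statements given to the prover.

### 4.4 Predicting the XOR

**Lemma 4.4.** *For any formulas, there is an $\mathsf{AC}^0[\oplus]$ circuit of size $n^{o(1)}$, with depth depending only on $C$ and the assumed primitives, that has the following property. On independent instances $\mathbf X_i(b_i)$ with uniform bits $b_i$, it has correlation at least $\varepsilon/2$ with $\sum_ib_i$.*

*Proof.* Let $s$ be the tuple of headers. For each $i$, the circuit evaluates party $i$'s second-round code on $s$ and the other parties' certificates. This gives the labels selected by their tables. It adds these labels, decodes the second message, and finally computes (4).

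Apart from constant-degree operations, this requires only sums of products of polylogarithmically many matrices of dimension $2^{O(m^2)}$. This includes computing $B^{-1}=\sum_{j\le\ell+2}N^j$.

An entry of a product of $\lceil(\log n)^{1/4}\rceil$ such matrices is an XOR of $2^{O((\log n)^{11/12})}$ ANDs. A constant number of rounds of such grouping computes each whole product. This proves the size and depth bounds.

The circuit's error bit is $Q(\sum_iv_i)$, where $v_i$ comes from party $i$'s keys evaluated at $s$. This bit is efficiently computable from the headers and keys.

By Assumption A, we may replace $s_1$ by a commitment to zeros and then make party 1's keys truly random. Those keys are now independent of $s$ and of the other $v_i$. By Claim 2.5, $v_1$ is indistinguishable from uniform for the quadratic test $Q(\,\cdot+\sum_{i>1}v_i)$. The error bit therefore has bias $\varepsilon-o(\varepsilon)$. ∎

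### 4.5 Hardness when one formula is satisfiable

**Lemma 4.5.** *There is $\theta=\varepsilon^{1-o(1)}$, independent of the formulas, such that the following holds. If $\varphi_i$ is satisfiable and every other $\varphi_j$ is unsatisfiable, then each circuit in $\mathcal C$ distinguishes $\mathbf X_i(0)$ from $\mathbf X_i(1)$ with advantage at most $\theta$.*

*Proof.* Fix a circuit in $\mathcal C$, and let $p_b$ be its acceptance probability on $\mathbf X_i(b)$.

*Step 1: remove the seed.* Make the following changes in order:

1. Generate all NIWI proofs using a satisfying assignment of $\varphi_i$.
2. Replace the header by a commitment to zeros.
3. Replace the outputs of the pseudorandom function by uniform bits.

By Assumption A, the total change in acceptance probability is at most $1/n$.

The instance is now an affine randomized function of the two codes. Indeed, the table is an additive sharing of the first-round code. For fixed coins, each certificate is a function of a single table bit, and so is affine in it.

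By Theorem 2.2, we may replace the circuit by a random polynomial of degree $D_0=(\log n)^{O(\log\log n)}=2^{o(m)}$, at a further cost of $1/n$.

*Step 2: switch to the cheater.* Fix any $c\in\mathrm{Sl}_b$. We apply Lemma 4.1 to the honest and cheating lists of first-message bits and label bits.

Fix a context $s$. For $j\ne i$, let $\kappa_j$ be the unique seed committed in $s_j$, or the zero seed if $s_j$ is not a commitment. Put $T^*_j=T(\kappa_j)$.

Since $\varphi_j$ is unsatisfiable, perfect soundness and binding imply that $\psi_{j,t,\beta}(s,\cdot)$ is satisfiable only if $\beta$ is the $t$th bit of $T_j^*$. So the hypothesis of Lemma 4.1 at $s$ involves only the first message and a subset of the labels selected by $T^*$.

These can be sampled by an affine randomized map from party $i$'s two messages, in the execution where the others send the first messages encoded by $T^*$ at $s$. Those are honest first messages with fixed coins. Lemma 4.3 therefore verifies the hypothesis.

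It follows that the honest and cheating codes are $\approx_{D/O(m)}$. This suffices, because $D_0\le D/O(m)$.

*Step 3: find the sign of the bias.* For fixed keys and obfuscator coins, the cheater's codes are affine in $c$. The same sampler is used for both values of $b$. Composing it with the test from Step 1 gives a random polynomial $\mathbf F$ of degree $D_0$ such that
$$\big|\Pr[\mathbf F(c)=1]-p_b\big|\le3/n\qquad\text{for every }c\in\mathrm{Sl}_b.$$

Suppose $\sigma=|p_0-p_1|\ge\varepsilon$. A threshold of $O(\sigma^{-2})$ independent copies of $\mathbf F$, negated if necessary, determines $b$ with error at most $\gamma_0/4$ on each such $c$. By Theorem 2.2, we may compute the threshold in degree $O(1/\sigma)$ with additional error $\gamma_0/4$.

By averaging, some fixed polynomial of degree $O(D_0/\sigma)$ satisfies the hypothesis of Theorem 2.3. Hence $\sigma=O(D_0\varepsilon)=\varepsilon^{1-o(1)}$. ∎

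### 4.6 Choosing the formulas

Say that party $i$ is *broken* for a tuple of formulas if some circuit in $\mathcal C$ distinguishes $\mathbf X_i(0)$ from $\mathbf X_i(1)$ with advantage greater than $3\theta$.

**Lemma 4.6.** *There is a tuple of unsatisfiable formulas for which no party is broken.*

*Proof.* Suppose not, and let $\mathcal U$ be the set of unsatisfiable formulas of length $\lambda$. A *template* is an index $i$ together with formulas $\varphi_j\in\mathcal U$ for all $j\ne i$. It *covers* $\varphi$ if party $i$ is broken when $\varphi_i=\varphi$.

Let $\mathcal V\subseteq\mathcal U$ be nonempty. For a uniform tuple in $\mathcal V^k$, some fixed party is broken with probability at least $1/k$. By averaging, some template covers a $1/k$ fraction of $\mathcal V$. Removing the covered formulas and repeating, we obtain at most $k\lambda+1$ templates that cover all of $\mathcal U$.

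Now consider the following nondeterministic circuit. On input $\varphi$, it guesses one of these templates and a circuit in $\mathcal C$. It estimates that circuit's advantage by running the sampler with $\varphi_i=\varphi$, and accepts if the estimate exceeds $2\theta$.

There are at most $2^{n^{O(\log n)}}$ choices of formula, template and circuit. By Hoeffding's inequality and a union bound, some fixed list of $n^{O(\log n)}$ random strings makes every estimate accurate to within less than $\theta$. Hardwire this list.

Every unsatisfiable $\varphi$ is accepted, because it is covered. No satisfiable $\varphi$ is accepted, by Lemma 4.5. The circuit has size $2^{O(\log^2n)}<2^{\lambda^\alpha}$, which contradicts Assumption B. ∎

*Proof of Theorem 1.2.* Fix the formulas from Lemma 4.6. To sample $\mathbf X$, choose a uniform bit $b$ and independent instances $\mathbf X_1(b),\dots,\mathbf X_k(b)$, and pad their concatenation to $n$ bits. Let $f$ be the bit committed in the first header, or $0$ if that header is not a commitment. Thus $f(\mathbf X)=b$.

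A circuit's correlation with $f$ equals its advantage in distinguishing $b=0$ from $b=1$. Change the bit in one instance at a time, hardwiring the other instances. This bounds the advantage by $3k\theta=\varepsilon^{1-o(1)}$, which proves item 1.

Given $k$ independent copies of $\mathbf X$, take party $i$'s instance from the $i$th copy and apply Lemma 4.4. This gives correlation at least $\varepsilon/2$ with $f^{\oplus k}$. For fewer copies, fix the remaining ones so that the correlation does not decrease. This proves item 2. ∎

## A Omitted proofs

### A.1 Proof of Claim 2.4

Let $g$ be the XOR of $D$ majorities on blocks of $64D^2+1$ bits. It is balanced. By Theorem 2.1, it has correlation at most $2^{-D}$ with degree-$D$ polynomials.

Counting the ones in each block gives an acyclic graph with $r=O(D^5)$ vertices and edge weights affine in $x$, such that $g(x)=aB(x)^{-1}\zeta$ for a fixed vector $\zeta$. Put
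$$M(x)=\begin{pmatrix}B(x)&\zeta\\a&0\end{pmatrix}.$$
Its first $r$ columns are independent. Its last column lies in their span exactly when $g(x)=0$.

Choose uniform $Z_0\in\mathbb F_2^{q\times(r+1)}$ and $h_0\in\mathbb F_2^r$. Write $Z_0M(x)=[Z\mid y]$, and output $(Z,\,y+Zh_0)$. This map is affine in $x$.

If $g(x)=0$, the output is distributed as $(Z,Zh)$ with $Z$ and $h$ uniform. If $g(x)=1$, then $M(x)$ is invertible and the output is uniform. Since $g$ is balanced, a degree-$D$ test with advantage $\sigma$ yields a degree-$D$ polynomial with correlation at least $\sigma$ with $g$. Hence $\sigma\le2^{-D}$.

This proves the case $q'=1$. For general $q'$, replace the columns one at a time, noting that $Zh$ is linear in $Z$ for fixed $h$. ∎

### A.2 Proof of Claim 2.5

Let $x_0$ be the initial vector of $R$, and let $M_{t,b}$ be its matrices. Put
$$x_t=x_{t-1}M_{t,z_t},\qquad x'_t=x_{t-1}M_{t,1-z_t}.$$
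Let $K^z$ consist of all the matrices and the vectors $x'_1,\dots,x'_\ell$.

The program $R^z$ has states $(\phi,x)\in\mathbb F_2\times\mathbb F_2^r$ and starts at $(1,0)$. At level $t$, it acts as follows:

- On the bit $z_t$, it maps $(\phi,x)$ to $(\phi,\,xM_{t,z_t})$.
- On the other bit, it maps $(\phi,x)$ to $(0,\ \phi x'_t+xM_{t,1-z_t})$.

It outputs the first coordinate of $x$. From the first level at which the input differs from $z$, its vector $x$ equals the state of $R$. This proves item 1.

For item 2, replace the pairs $(x_t,x'_t)$ by uniform pairs in the order $t=1,\dots,\ell$. At step $t$, the vector $x_{t-1}$ is uniform and is used only in the product $x_{t-1}[M_{t,0}\mid M_{t,1}]$. With the later matrices fixed, all later values are linear in $x_t$. So each step costs at most $2^{-D}$, by the transpose of Claim 2.4. At the end, $K^z$ and $R(z)=(x_\ell)_1$ are jointly uniform. ∎
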